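# Non-semisimple modular categories are logarithmic: the Etingof–Gelaki exponent problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-degenerate braided finite tensor category with diagonalizable double braiding is semisimple. It follows that a finite-dimensional Hopf algebra is semisimple and cosemisimple if and only if its exponent is finite and nonzero in the ground field. This answers a 1999 question of Etingof and Gelaki in every characteristic. It also follows that a simple, ℕ-graded, self-contragredient, $C_2$-cofinite vertex operator algebra is either rational or has a logarithmic module. Over ℂ, we characterize all braided finite tensor categories whose double braiding has finite order.

## 1. Introduction

### The problem

Let $H$ be a finite-dimensional Hopf algebra over a field $k$, with antipode $S$, iterated product $m^{[n]}$ and iterated coproduct $\Delta^{[n]}$. There are two notions of exponent, either of which may be infinite.

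Kashina's exponent $\exp_0(H)$ [Ka] is the least $n\ge1$ for which the Adams operation $\Psi_n=m^{[n]}\Delta^{[n]}$ equals $h\mapsto\varepsilon(h)1$. The exponent $\exp(H)$ of Etingof and Gelaki [EG1] is defined in the same way from
$$m^{[n]}(1\otimes S^{-2}\otimes\cdots\otimes S^{-2n+2})\Delta^{[n]}.$$
It equals the order of the Drinfeld element $u$ of the double $D(H)$.

**Question** [EG1, Question 5.3]. If $u$ is semisimple, must $H$ and $H^*$ be semisimple, (1) in characteristic zero, (2) in characteristic $p$?

Part (1) is equivalent to asking whether finite exponent forces semisimplicity. It reappears in the introduction of [EG2].

The same problem arises in conformal field theory. Non-semisimple theories are called "logarithmic" because, in examples, $L(0)$ and the twist $e^{2\pi iL(0)}$ have nontrivial Jordan blocks. The question is whether such blocks must always occur.

### Best previous results

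- Etingof and Gelaki [EG1] proved (1) when $H$ has a nontrivial skew-primitive element, and (2) for group algebras.
- Li and Zhu [LZ] and Li [Li] proved (1), for both exponents, when the coradical of $H$ is a Hopf subalgebra.
- Kashina, Sommerhäuser and Zhu [KSZ] proved the related Cauchy theorem: for semisimple $H$ in characteristic zero, every prime dividing $\dim H$ divides $\exp(H)$.
- Dehn twists have infinite order in the mapping class group representations of small quantum $\mathfrak{sl}_2$ [DGGPR]. For any modular category, Müller and Woike [MW] reduced the order of non-separating Dehn twists to the order of the ribbon twist.
- Logarithmic modules have been constructed for particular families of $C_2$-cofinite vertex operator algebras; see [AM]. Known criteria for rationality include semisimplicity of the Zhu algebra [M1] and modular invariance of the ordinary one-point functions [WY].

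To my knowledge, both parts of the Question and its categorical and vertex-algebraic versions were open in general.

### New results

Write $M_{X,Y}=c_{Y,X}c_{X,Y}$ for the double braiding. An object $X$ is *transparent* if $M_{X,Y}=1$ for all $Y$. The transparent objects form the *Müger center*, and the category is *non-degenerate* if its Müger center is $\mathrm{Vec}$. An endomorphism is *diagonalizable* if it is annihilated by a polynomial without repeated roots.

**Theorem A.** Let $\mathcal B$ be a braided finite tensor category over an algebraically closed field $k$. Suppose its Müger center is $\mathrm{Vec}$, or that $\operatorname{char}k\ne2$ and its Müger center is $\mathrm{sVec}$. If every $M_{X,Y}$ is diagonalizable, then $\mathcal B$ is semisimple.

**Theorem B.** For a finite-dimensional Hopf algebra $H$ over any field $k$, the following are equivalent:

1. $H$ and $H^*$ are semisimple.
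2. The Drinfeld element $u\in D(H)$ is semisimple.
3. $\exp(H)$ is finite and nonzero in $k$.
4. $\exp_0(H)$ is finite and nonzero in $k$.

Thus both parts of the Question have a positive answer.

**Theorem C.**

1. A modular category (a non-degenerate ribbon finite tensor category) is semisimple if and only if its twist is diagonalizable on every object. If it is not semisimple and $\operatorname{char}k=0$, then every non-separating Dehn twist has infinite order in its projective mapping class group representations of closed surfaces.
2. A simple, ℕ-graded, self-contragredient, $C_2$-cofinite vertex operator algebra is rational if and only if $L(0)$ acts semisimply on all its grading-restricted generalized modules.

Non-semisimple symmetric categories show that Theorem A needs a hypothesis on the Müger center. The next theorem describes exactly what happens without one.

**Theorem D.** For a braided finite tensor category $\mathcal B$ over ℂ, the following are equivalent:

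1. The double braiding has finite order.
2. Every $M_{X,Y}$ is diagonalizable.
3. $\mathcal B$ admits a braided tensor functor to a braided fusion category.
4. The projective cover of the unit object is transparent.

### Method and credit

Our method resembles an idea of Grinberg [G]. Without commutativity or cocommutativity, Adams operations are not closed under composition. After a permutation of the tensor factors is inserted they are, and composing them becomes a calculation with permutations. (The ungraded case is due to Pirashvili and to [KSZ].) Grinberg also suggests working with operations that have several inputs and outputs.

In our setting the permutation is the long cycle. In §2, an Adams operation is obtained by contracting a cyclically permuted operation on a tensor power of $H$, whose powers are easy to compute. In §§3–5 the cycle becomes a cyclic braid. A composition formula shows that certain traces of these braids satisfy a linear recurrence, and reduction modulo a prime then controls the Cartan matrix.

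Several ideas are borrowed:

- Rotation operators come from the theory of Frobenius–Schur indicators [KSZ, NS, S1].
- Their relation to the Drinfeld center in the semisimple case is due to [KSZ, NS].
- The reduction modulo $p$ follows McKay's proof of Cauchy's theorem, as adapted in [KSZ].
- The last step of §5 is the Cartan matrix argument of Lorenz [Lo] and Etingof–Ostrik [EO].

## 2. Adams operations and the long cycle

Here we prove (4)⇒(1) in Theorem B. We use two classical facts [R]: the antipode has finite order, and $\operatorname{Tr}(S^2)\neq0$ if and only if $H$ and $H^*$ are semisimple.

**Lemma 2.1.** For $n\ge2$, define an operator $E$ on $H^{\otimes(n-1)}$ by
$$E(x_1\otimes\cdots\otimes x_{n-1})=\Delta^{[n-1]}(Sx_1)\,(x_2\otimes\cdots\otimes x_{n-1}\otimes1).$$
Then $\operatorname{Tr}E=\operatorname{Tr}(\Psi_{n-1}S)$ and $E^n=(S^2)^{\otimes(n-1)}$.

*Proof.* Choose dual bases $e_i,e^i$ and write $a=Se_{i_1}$. Then
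$$\operatorname{Tr}E=\sum\langle e^{i_1},a_{(1)}e_{i_2}\rangle\langle e^{i_2},a_{(2)}e_{i_3}\rangle\cdots\langle e^{i_{n-1}},a_{(n-1)}\rangle=\sum_{i_1}\langle e^{i_1},a_{(1)}\cdots a_{(n-1)}\rangle .$$
This proves the first claim.

For left modules $A,B$, the space of coinvariants of $A\otimes B$ is its quotient by the relations $[ha\otimes b]=[a\otimes S(h)b]$. Hence $y\mapsto[y\otimes1]$ identifies $H^{\otimes(n-1)}$ with the coinvariants of $H^{\otimes n}$, and $[y\otimes h]=[S^{-1}(h)y\otimes1]$.

On these coinvariants consider the rotation
$$[x\otimes y]\longmapsto[y\otimes S^2x]\qquad(x\in H,\ y\in H^{\otimes(n-1)}).$$
It is well defined because $[y\otimes S^2(hx)]=[S(h)y\otimes S^2x]$. Under our identification it is $E$. Its $n$-th power applies $S^2$ to every factor, which proves the second claim. ∎

Suppose that $N=\exp_0(H)$ is finite and nonzero in $k$. Let $p=\operatorname{char}k$ if this is positive, and otherwise let $p$ be any prime not dividing $N$. Choose a power $q>1$ of $p$ with $q\equiv1\pmod N$, and take $n=q$.

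Since $\Psi_r$ is the $r$-th convolution power of the identity, $\Psi_{q-1}(h)=\varepsilon(h)1$. So $\operatorname{Tr}E=1$, and
$$\operatorname{Tr}(S^2)^{q-1}=\operatorname{Tr}(E^q)\equiv(\operatorname{Tr}E)^q=1\pmod p .$$
In characteristic $p$ this is an equality. In characteristic zero it is a congruence of algebraic integers, since the eigenvalues of $E$ are roots of unity. In both cases $\operatorname{Tr}(S^2)\ne0$, which proves (4)⇒(1).

## 3. Partial traces

In §§3–5, $k$ is algebraically closed and $\mathcal B$ is a strict braided finite tensor category. We use standard terminology and facts from [EGNO]. We write $XY$ for $X\otimes Y$ and $X^n$ for $X^{\otimes n}$. Juxtaposition of morphisms means composition. No pivotal structure is assumed.

Let $Q$ be a projective generator, and let $\pi\in k[x]$ be the minimal polynomial of $M_{Q,Q}$. Then $\pi(0)\ne0$. By naturality and exactness of $\otimes$,
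$$\pi(M_{X,Y})=0\quad\text{for all }X,Y.$$

Let $\mathrm{ev}_Y:Y^*Y\to\mathbf1$ and $\mathrm{coev}_Y:\mathbf1\to YY^*$ be the duality maps, and put $\eta_Y=c_{Y,Y^*}\mathrm{coev}_Y$. This is the coevaluation that makes $Y^*$ a right dual of $Y$. In particular, every morphism $\mathbf1\to Y^*Y$ has the form $(1\otimes\kappa)\eta_Y$ for some $\kappa\in\operatorname{End}(Y)$.

For $F:YA\to YB$ define
$$\operatorname{tr}_Y(F)=(\mathrm{ev}_Y\otimes1_B)(1_{Y^*}\otimes F)(\eta_Y\otimes1_A):A\to B.$$
This does not depend on the choice of dual.

**Lemma 3.1.**

(a) $\operatorname{tr}_Y((1\otimes b)F(1\otimes a))=b\operatorname{tr}_Y(F)\,a$ and $\operatorname{tr}_Y(F\otimes1)=\operatorname{tr}_Y(F)\otimes1$.

(b) For $s:Y'\to Y$ and $F:YA\to Y'B$, we have $\operatorname{tr}_Y((s\otimes1)F)=\operatorname{tr}_{Y'}(F(s\otimes1))$.

(c) $\operatorname{tr}_Y(c_{Y,Y})=1_Y$.

(d) For $F:YY'A\to YY'B$, we have $\operatorname{tr}_{Y'}\operatorname{tr}_Y(F)=\operatorname{tr}_{YY'}(F(M_{Y,Y'}\otimes1_A))$.

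*Proof.* Part (a) is immediate. Part (b) follows from $\mathrm{ev}_Y(1\otimes s)=\mathrm{ev}_{Y'}(s^*\otimes1)$ and $(s^*\otimes1)\eta_Y=(1\otimes s)\eta_{Y'}$. For (c), the hexagon axiom and naturality give
$$\operatorname{tr}_Y(c_{Y,Y})=(\mathrm{ev}_Y\otimes1)\,c_{Y,Y^*Y}\,(\mathrm{coev}_Y\otimes1)=(1\otimes\mathrm{ev}_Y)(\mathrm{coev}_Y\otimes1)=1.$$

For (d), put $U=YY'$, with dual $Y'^*Y^*$. Write $(1\otimes\eta_Y\otimes1)\eta_{Y'}=(1\otimes\kappa)\eta_U$. Then
$$\operatorname{tr}_{Y'}\operatorname{tr}_Y(F)=\operatorname{tr}_U(F(\kappa\otimes1))\quad\text{for all }F.$$
To find $\kappa$, take
$$F=c_{U,U}=(1\otimes c_{Y,Y'}\otimes1)(c_{Y,Y}\otimes c_{Y',Y'})(1\otimes c_{Y',Y}\otimes1).$$
By naturality, (a) and (c), the right side is $\kappa$. By (a), (c) and the braid relation,
$$\operatorname{tr}_Y(F)=(c_{Y,Y'}\otimes1)(1\otimes c_{Y',Y'})(c_{Y',Y}\otimes1)=(1\otimes c_{Y',Y})(c_{Y',Y'}\otimes1)(1\otimes c_{Y,Y'}).$$
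Applying $\operatorname{tr}_{Y'}$ gives $\kappa=M_{Y,Y'}$. ∎

## 4. Operations on central objects

An object of the Drinfeld center $\mathcal Z(\mathcal B)$, or *central object*, is an object $W$ with natural isomorphisms $\sigma_Y:WY\to YW$ satisfying $\sigma_{YY'}=(1\otimes\sigma_{Y'})(\sigma_Y\otimes1)$. We use two known results.

**(F1)** (Day–Street, Bruguières–Virelizier; see [S2, §2.7].) For $P\in\mathcal B$, the coend $Z(P)=\int^YY^*PY$ exists. Let $j_Y:Y^*PY\to Z(P)$ be its structure maps. Then $Z(P)$ is a central object, and
$$(\mathrm{ev}_Y\otimes1)(1_{Y^*}\otimes\sigma_Y)(1_{Y^*}\otimes j_{\mathbf1}\otimes1_Y)=j_Y .$$

**(F2)** ([EGNO, §8.6], [S2, Theorem 1.1 and §4].) The Drinfeld center of a finite tensor category is a non-degenerate braided finite tensor category. In any non-degenerate braided finite tensor category, a full tensor subcategory $\mathcal D$ closed under direct sums, subquotients and duals satisfies $\mathcal D''=\mathcal D$. Here $\mathcal D'$ consists of the objects whose double braiding with every object of $\mathcal D$ is the identity.

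Let $A\odot X$ denote $AX$ with the half-braiding $\sigma_Y=(c_{A,Y}\otimes1)(1\otimes c_{Y,X}^{-1})$. Call a central object $W$ *even* if $\sigma_Y=c_{W,Y}$ for all transparent $Y$. If $\mathcal B$ is non-degenerate, every central object is even.

**Lemma 4.1.** Every even central object is a subquotient of a finite direct sum of objects $A\odot X$.

*Proof.* Such subquotients form a subcategory $\mathcal D\subset\mathcal Z(\mathcal B)$ as in (F2). If $W\in\mathcal D'$, then testing against $Y\odot\mathbf1$ and $\mathbf1\odot Y$ gives $c_{Y,W}^{-1}=\sigma_Y=c_{W,Y}$ for all $Y$. So $W$ is transparent and carries the standard half-braiding. Every even object therefore lies in $\mathcal D''=\mathcal D$. ∎

Let $W$ be a central object. For morphisms $w:P\to W$ and $g:YP\to PY$ in $\mathcal B$, define
$$w\cdot g=\operatorname{tr}_Y\big(\sigma_Y(w\otimes1_Y)g\big):P\to W.$$
Given also $g':Y'P\to PY'$, define
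$$g*g'=(g\otimes1_{Y'})(1_Y\otimes g')(M_{Y,Y'}\otimes1_P):YY'P\to PYY'.$$

**Lemma 4.2 (composition formula).** $w\cdot(g*g')=(w\cdot g)\cdot g'$.

*Proof.* By Lemma 3.1(d), the left side equals
$$\operatorname{tr}_{Y'}\operatorname{tr}_Y\Big((1_Y\otimes\sigma_{Y'})\big(\sigma_Y(w\otimes1)g\otimes1_{Y'}\big)(1_Y\otimes g')\Big).$$
By Lemma 3.1(a), this is $\operatorname{tr}_{Y'}\big(\sigma_{Y'}((w\cdot g)\otimes1)g'\big)$. ∎

Put $\vartheta_W=\operatorname{tr}_W(\sigma_W)\in\operatorname{End}_{\mathcal B}(W)$.

**Lemma 4.3.**

(a) $w\cdot1_{PP}=\vartheta_Ww$, and $\vartheta$ commutes with morphisms of central objects.

(b) $\pi(\vartheta_W)=0$ for every even $W$.

*Proof.* (a) By Lemma 3.1(b) and naturality of $\sigma$,
$$\operatorname{tr}_P(\sigma_P(w\otimes1))=\operatorname{tr}_W((w\otimes1)\sigma_P)=\operatorname{tr}_W(\sigma_W(1\otimes w))=\vartheta_Ww .$$
For a morphism $f:(W,\sigma)\to(W',\sigma')$ of central objects, this gives
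$$\vartheta_{W'}f=\operatorname{tr}_W(\sigma'_W(f\otimes1))=\operatorname{tr}_W((1\otimes f)\sigma_W)=f\vartheta_W.$$

(b) By (a) and Lemma 4.1, we may assume $W=A\odot X^*$. Put $e=1_A\otimes\mathrm{ev}_X:WX\to A$. Naturality of the braiding gives
$$(1_Y\otimes\mathrm{ev}_X)(c_{Y,X^*}^{-1}\otimes1_X)=(\mathrm{ev}_X\otimes1_Y)(1_{X^*}\otimes c_{Y,X}).$$
Therefore
$$\begin{aligned}(1_Y\otimes e)(\sigma_Y\otimes1_X)&=c_{A,Y}(e\otimes1_Y)(1_W\otimes c_{Y,X})\\&=(1_Y\otimes e)(c_{W,Y}\otimes1_X)(1_W\otimes M_{Y,X}).\end{aligned}$$
Take $Y=W$ and apply $\operatorname{tr}_W$. Lemma 3.1(a),(c) gives
$$e(\vartheta_W\otimes1_X)=eM_{W,X}.$$
Since $\vartheta_W\otimes1$ commutes with $M_{W,X}$, we obtain $e(\pi(\vartheta_W)\otimes1)=e\,\pi(M_{W,X})=0$. The map $f\mapsto e(f\otimes1_X)$ is the duality bijection $\operatorname{Hom}(W,AX^*)\to\operatorname{Hom}(WX,A)$. Hence $\pi(\vartheta_W)=0$. ∎

For $f\in\operatorname{End}(X)$, let $\operatorname{Tr}(f\mid\operatorname{Hom}(X,V))$ denote the ordinary trace of the linear map $b\mapsto bf$.

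**Lemma 4.4.** Let $P$ be projective. There is a linear functional $\Phi$ on $\operatorname{Hom}_{\mathcal B}(P,Z(P))$ such that, for all $Y$ and all $g:YP\to PY$,
$$\Phi(j_{\mathbf1}\cdot g)=\operatorname{Tr}\big(g\,c_{P,Y}\mid\operatorname{Hom}(PY,\mathbf1)\big).$$

*Proof.* For $h:P\to Y^*PY'$, define
$$L_h:\operatorname{Hom}(PY',\mathbf1)\to\operatorname{Hom}(PY,\mathbf1),\qquad L_h(b)=\mathrm{ev}_Y(1_{Y^*}\otimes b\otimes1_Y)(h\otimes1_Y).$$
For $s:Y'\to Y$, let $s^\#(b)=b(1_P\otimes s)$. Then
$$L_{(1\otimes1\otimes s)h}=L_hs^\#,\qquad L_{(s^*\otimes1\otimes1)h}=s^\#L_h .$$
These two operators have the same trace. So the functionals $h\mapsto\operatorname{Tr}L_h$ on $\operatorname{Hom}(P,Y^*PY)$ are dinatural in $Y$.

Since $P$ is projective, the functor $\operatorname{Hom}(P,-)^*$ is exact, hence represented by an object $I$. Our functionals thus form a dinatural family of morphisms $Y^*PY\to I$, which factors through $Z(P)$. This gives a functional $\Phi$ with $\Phi(j_Yh)=\operatorname{Tr}L_h$.

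By (F1), $j_{\mathbf1}\cdot g=j_Yh$ for $h=(1\otimes g)(\eta_Y\otimes1_P)$. For this $h$,
$$L_h(b)=\operatorname{tr}_Y(bg\otimes1_Y)=\operatorname{tr}_Y\big((1_Y\otimes bg)(c_{Y,Y}\otimes1_P)(1_Y\otimes c_{P,Y})\big)=b\,g\,c_{P,Y}.$$
The second equality is naturality of the braiding, and the third is Lemma 3.1(a),(c). ∎

## 5. Proof of Theorem A

We treat the two cases together.

- In **Case I** the Müger center is $\mathrm{Vec}$, and we put $\psi=0$.
- In **Case II** it is $\mathrm{sVec}$, and $\psi$ is the odd line. Then $\psi\psi\cong\mathbf1$ and $c_{\psi,\psi}=-1$, so $\operatorname{tr}_\psi(1_\psi)=-1$ by Lemma 3.1(c).

For an object $X$ and $f\in\operatorname{End}(X)$, put
$$\begin{aligned}\tau(f)&=\operatorname{Tr}(f\mid\operatorname{Hom}(X,\mathbf1))-\operatorname{Tr}(f\mid\operatorname{Hom}(X,\psi))\in k,\\ \ell(X)&=\dim\operatorname{Hom}(X,\mathbf1)-\dim\operatorname{Hom}(X,\psi)\in\mathbb Z.\end{aligned}$$

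### Step 1. Traces of cyclic braids satisfy a recurrence

Fix a projective object $P$. On $P^n$ consider the cyclic braid $\delta_n=c_{P^{n-1},P}$ and the full twist $\Theta_n$, given by
$$\Theta_0=1,\qquad\Theta_{m+1}=(\Theta_m\otimes1_P)M_{P^m,P}.$$
The standard identity for the full twist in the braid group says that $\delta_n^{\,n}=\Theta_n$. Define
$$t_m(P)=\tau(\delta_{m+1}^{\,m})\qquad(m\ge0).$$

**Proposition 5.1.** If $\pi(x)=\sum_ia_ix^i$, then $\sum_ia_it_{m+i}(P)=0$ for all $m\ge0$.

*Proof.* Regard $g_m=\Theta_m\otimes1_P$ as a morphism $YP\to PY$ with $Y=P^m$. Then $g_{m+1}=g_m*1_{PP}$. Put $W=Z(P)$ and $w=j_{\mathbf1}$. Lemmas 4.2 and 4.3(a) give
$$w\cdot g_m=\vartheta_W^mw.$$
Also $g_mc_{P,P^m}\delta_{m+1}=\Theta_{m+1}$, so $g_mc_{P,P^m}=\delta_{m+1}^m$. By Lemma 4.4,
$$\operatorname{Tr}\big(\delta_{m+1}^m\mid\operatorname{Hom}(P^{m+1},\mathbf1)\big)=\Phi(\vartheta_W^mw).\tag{1}$$
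In Case I, the proposition now follows from Lemma 4.3(b).

In Case II, the double braiding of $\psi\odot\mathbf1$ with $W$ in $\mathcal Z(\mathcal B)$ has the form $\sigma_\psi c_{\psi,W}=1_\psi\otimes\omega$. Here $\omega$ is an automorphism of the central object $W$, and $\omega^2=1$ because $\psi\psi\cong\mathbf1$. So $\omega$ is the identity on the image of $1+\omega$, and this image is even.

For any $v:P\to W$,
$$v\cdot c_{\psi,P}=\operatorname{tr}_\psi(\sigma_\psi c_{\psi,W})\,v=-\omega v.$$
Since $\psi$ is transparent,
$$(g_m*c_{\psi,P})\,c_{P,P^m\psi}=\delta_{m+1}^m\otimes1_\psi .$$
Apply Lemmas 4.2 and 4.4, and use $\operatorname{Hom}(X\psi,\mathbf1)\cong\operatorname{Hom}(X,\psi)$. We get
$$\operatorname{Tr}\big(\delta_{m+1}^m\mid\operatorname{Hom}(P^{m+1},\psi)\big)=-\Phi(\omega\vartheta_W^mw).\tag{2}$$
Subtracting (2) from (1) gives $t_m(P)=\Phi(\vartheta_W^m(1+\omega)w)$. By Lemma 4.3, $\pi(\vartheta_W)(1+\omega)=0$, and the recurrence follows. ∎

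### Step 2. A Fermat congruence

From now on assume that the double braiding is diagonalizable, so that $\pi$ has distinct nonzero roots $\lambda_1,\dots,\lambda_r$.

**Proposition 5.2.** There are a prime $p$ and a power $q>1$ of $p$ such that
$$\ell(P^q)\equiv\ell(P)\pmod p$$
for every indecomposable projective $P$. Moreover, $\operatorname{char}k\in\{0,p\}$, and $p$ is odd in Case II.

*Proof.* By Proposition 5.1, there are scalars $b_j(P)\in k$ with
$$t_m(P)=\sum_jb_j(P)\lambda_j^m\qquad(m\ge0).$$
Let $R\subset k$ be the subring generated by the $\lambda_j^{\pm1}$, the $b_j(P)$ for the finitely many indecomposable projectives $P$, and, in Case II, $1/2$.

The ring $R$ is finitely generated, so its quotient by a maximal ideal is a finite field $\mathbb F_q$. Let $p$ be the characteristic of this field; it has the two stated properties. Extend the quotient map to a homomorphism $\rho$ from the integral closure of $R$ in $k$ to $\overline{\mathbb F}_q$.

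We compute $\rho(t_{q-1}(P))$ in two ways. First, $\rho(\lambda_j)^{q-1}=1$ for all $j$, so
$$\rho(t_{q-1}(P))=\rho(t_0(P))=\ell(P)\bmod p .$$

Second, let $\xi$ be an eigenvalue of $\delta_q$ on $\operatorname{Hom}(P^q,\mathbf1)$ or $\operatorname{Hom}(P^q,\psi)$. The operator $\delta_q^q=\Theta_q$ is the product of the operators $M_{P^i,P}\otimes1$ for $1\le i<q$. These commute by naturality, and each is annihilated by $\pi$. Thus $\xi^q$ is a product of roots of $\pi$.

It follows that $\xi$ is integral over $R$ and that $\rho(\xi^{q-1})^q=1$. In characteristic $p$ this forces $\rho(\xi^{q-1})=1$. Summing over the eigenvalues, with multiplicities and signs, gives
$$\rho(t_{q-1}(P))=\ell(P^q)\bmod p .\qquad∎$$

### Step 3. The Cartan matrix

Let $G$ be the Grothendieck ring of $\mathcal B$, let $K$ be the Grothendieck group of projective objects, and let $C:K\to G$ be the Cartan map. Tensoring with a projective object is exact and takes projective values. So $K$ is a $G$-module and $C$ is $G$-linear. The tensor product makes $K$ a ring, possibly without unit, in which $xy=C(x)y$. This ring is commutative because $\mathcal B$ is braided.

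The map $x\mapsto x^q$ is $\mathbb F_p$-linear on $K/pK$. Hence Proposition 5.2 gives
$$\ell(x^q)=\ell(x)\quad\text{for all }x\in K/pK .$$

Suppose $x\in K/pK$ and $C(x)=0$ in $G/pG$. Then $x^2=0$, so $\ell(x)=0$. The same applies to $[V]x$ for every simple object $V$. By duality, $\ell([V]x)$ is the coefficient of the projective cover of $V^*$ in $(1-[\psi])x$. Therefore
$$C(x)=0\text{ in }G/pG\quad\Longrightarrow\quad(1-[\psi])x=0\text{ in }K/pK.\tag{3}$$

In Case I put $\Lambda=\mathbb Z$ and $z=1$. In Case II put $\Lambda=\mathbb Z[1/2]$ and $z=(1-[\psi])/2$. Then $z$ is an idempotent of $G\otimes\Lambda$. The free $\Lambda$-modules $z(K\otimes\Lambda)$ and $z(G\otimes\Lambda)$ have the same rank, because taking projective covers commutes with tensoring by $\psi$.

By (3), the map that $C$ induces between these modules is injective modulo $p$. Its determinant is thus nonzero modulo $p$, and hence nonzero in $k$. So, in $G\otimes k$, the element $z$ is a linear combination of classes of projective objects.

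Finally, put $d(X)=\mathrm{ev}_X\eta_X\in k$. This is the quantum trace of the natural Drinfeld morphism $X\to X^{**}$, so it is additive on exact sequences [EGNO, §4.7]. It therefore defines a linear functional on $G\otimes k$. We have $d(\mathbf1)=1$ and, in Case II, $d(\psi)=-1$. So $d(z)=1$ in both cases.

Consequently $d(P)\neq0$ for some projective $P$. Then $\mathbf1$ is a direct summand of the projective object $P^*P$. Every object $X=X\otimes\mathbf1$ is therefore projective, and $\mathcal B$ is semisimple. This proves Theorem A. ∎

## 6. Proofs of Theorems B, C and D

### Proof of Theorem B

We use the following results of [EG1, Theorems 2.5, 4.3, 4.8 and §4].

- $\exp(H)$ is the order of $u$, and also the order of $\mathcal R_{21}\mathcal R$, where $\mathcal R$ is the R-matrix of $D(H)$.
- The eigenvalues of $u$ are roots of unity.
- If $H$ and $H^*$ are semisimple, then $S^2=1$ and $\exp(H)$ divides $(\dim H)^3$.

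The first two give (2)⇔(3). Conditions (1), (3) and (4) are unaffected by field extension, so we may assume that $k$ is algebraically closed.

If (1) holds, then $\exp_0(H)=\exp(H)$ divides $(\dim H)^3$, and $\dim H=\operatorname{Tr}(S^2)\ne0$ in $k$. This gives (3) and (4). We proved (4)⇒(1) in §2.

If (3) holds, the double braiding of $\operatorname{Rep}D(H)\simeq\mathcal Z(\operatorname{Rep}H)$ is annihilated by the separable polynomial $x^{\exp(H)}-1$. By (F2) and Theorem A, $D(H)$ is semisimple. By a theorem of Radford [R], this is equivalent to (1). ∎

### Proof of Theorem C

(1) If the twist $\theta$ is diagonalizable on every object, then
$$M_{X,Y}=\theta_{XY}(\theta_X^{-1}\otimes1)(1\otimes\theta_Y^{-1})$$
is a product of commuting diagonalizable endomorphisms, and Theorem A applies. The converse is Schur's lemma.

In characteristic zero, a non-diagonalizable twist has infinite order. By [MW], the order of a non-separating Dehn twist in the representation attached to a closed surface equals the order of $\theta$.

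(2) Let $V$ be such a vertex operator algebra. By a recent theorem presented in McRae [M2], which builds on [M1], its grading-restricted generalized modules form a modular category with twist $e^{2\pi iL(0)}$. This is our only use of [M2].

If $L(0)$ acts semisimply on all these modules, part (1) shows that the category is semisimple. Every finitely generated weak $V$-module belongs to this category [M1, Proposition 2.11]. So every weak module is a sum of simple ordinary modules, and $V$ is rational.

Conversely, if $V$ is rational, each grading-restricted generalized module is a direct sum of simple modules. On each of them the nilpotent part of $L(0)$, being a module endomorphism, vanishes. ∎

### Proof of Theorem D

Let $\mathcal E$ be the Müger center of $\mathcal B$. By Deligne's theorem [De], there is a surjective symmetric tensor functor from $\mathcal E$ to $\mathcal E_0$, where $\mathcal E_0$ is $\mathrm{Vec}$ or $\mathrm{sVec}$. Its right adjoint sends $\mathbf1$ to a commutative algebra $A\in\mathcal E$ whose module category $\mathcal E_A$ is equivalent to $\mathcal E_0$ [BN]. In particular $A$ is simple as a module over itself. This remains true in $\mathcal B$, since $\mathcal E$ is closed under subobjects.

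A simple algebra in a finite tensor category is exact [CST]. The modules over a connected exact commutative algebra in a braided finite tensor category form a finite tensor category [SY]. So $\mathcal B_A$ is a finite tensor category.

Since $A$ is transparent, $c$ descends to a braiding on the quotients $X\otimes_AY$, and $X\mapsto A\otimes X$ is a braided tensor functor $\mathcal B\to\mathcal B_A$. Under the isomorphism $N\otimes_A(A\otimes X)\cong N\otimes X$, the double braiding of $\mathcal B_A$ becomes $M_{N,X}$. Hence the Müger center of $\mathcal B_A$ is $\mathcal E_A\simeq\mathcal E_0$.

(1)⇒(2) is clear.

(2)⇒(3) and (4). The polynomial $\pi$ annihilates the double braiding of $\mathcal B_A$. By Theorem A, $\mathcal B_A$ is a fusion category, which gives (3). The forgetful functor $\mathcal B_A\to\mathcal B$ has an exact left adjoint, so it preserves injectives, and $A$ is injective in $\mathcal B$. Thus $A^*$ is a transparent projective object that surjects onto $\mathbf1$. This gives (4).

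(4)⇒(3). If $P\ne0$ is transparent and projective, then $A\otimes P$ is a nonzero projective object of $\mathcal B_A$ lying in $\mathcal E_A$. It is a direct sum of invertible objects. So an invertible object is projective, and $\mathcal B_A$ is a fusion category.

(3)⇒(1). Tensor functors are faithful, and the double braiding of a complex braided fusion category has finite order [E]. ∎
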